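# Square Root Spectral Gaps for Convex Cocompact Hyperbolic Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a convex cocompact hyperbolic manifold of any dimension, with critical exponent $\delta$, has only finitely many resonances in $\Re s>\max(\delta/2,\delta_*)+\epsilon$. Here $\delta_*$ is the growth rate of the part of the group which almost preserves a proper subspace. For groups with algebraic entries, it is the supremum of the critical exponents of the subgroups which are not Zariski dense. When $\delta_*\le\delta/2$, this is the bound conjectured by Jakobson and Naud. The main technical result is a square root bound for oscillatory matrices indexed by the limit set, which we obtain from Schatten norm inequalities and the equidistribution of *holonomy* at exponentially small scales.

## 1. Introduction

Fix $n\ge2$ and a torsion-free, nonelementary, convex cocompact subgroup $\Gamma<G=\mathrm{SO}(n,1)^\circ$ for which $X=\Gamma\backslash\mathbb H^n$ is noncompact. Write $\Lambda$ for its limit set and $\delta$ for its critical exponent. The resolvent $(\Delta_X-s(n-1-s))^{-1}$ continues meromorphically to $\mathbb C$ [MM87], and its poles are the *resonances*. The rightmost one is $\delta$. The position of the others controls the error terms in wave decay and in the counting of closed geodesics.

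Dolgopyat's method [Dol98] gives a strip to the left of $\delta$ free of other resonances, by the works of Naud [Nau05] and Stoyanov [Sto11]. Sarkar–Winter [SW21] extended the underlying spectral bounds to transfer operators twisted by holonomy, and deduced exponential mixing of the frame flow. These arguments produce a small, unspecified strip. It is natural to ask how wide the strip really is, once finitely many resonances are set aside.

Jakobson–Naud [JN12] conjectured for surfaces that only finitely many resonances satisfy $\Re s>\delta/2+\epsilon$, and that $\delta/2$ is optimal. The same threshold is the expected one in higher dimensions (see [DZ16]). It amounts to square root cancellation in sums over $\Gamma$.

Progress has come mainly from the fractal uncertainty principle of Dyatlov–Zahl [DZ16]. Bourgain–Dyatlov [BD18] passed below the Lax–Phillips line $\Re s=\frac{n-1}2$ for all surfaces. Cohen's theorem [Coh25] does so in higher dimensions when $\Lambda$ is porous on lines [Tao24, JZZ26]. Quantitative improvements appear in [BD17, BLT23, Soa26] and in the work of Cohen–Dyatlov [CD26], who obtain a gap of $\frac1{40}$ for surfaces with $\delta=\frac12$. The conjectured gap there is $\frac14$. None of these results reaches $\delta/2$.

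Fix $o\in\mathbb H^n$ and write $|g|=d(o,go)$. Define
$$\delta_*=\lim_{A\to\infty}\limsup_{r\to\infty}\frac1r\log\sup_{W,W'}\#\big\{\gamma\in\Gamma:|\gamma|\le r,\ \operatorname{dist}(\gamma w,W')\le e^{-Ar}\text{ for all unit }w\in W\big\},$$
where $W,W'$ range over proper nonzero subspaces of $\mathbb R^{n+1}$ of equal dimension. Put $\sigma_\Gamma=\max(\delta/2,\delta_*)$. Our main theorem is the following.

**Theorem 1.1.** *For all $\epsilon>0$, the manifold $X$ has only finitely many resonances with $\Re s>\sigma_\Gamma+\epsilon$.*

For groups with algebraic entries, which include the convex cocompact thin subgroups of arithmetic lattices, $\delta_*$ has a simple meaning.

**Theorem 1.2.** *If the entries of the elements of $\Gamma$ are algebraic, then $\delta_*$ is the supremum of the critical exponents of the subgroups of $\Gamma$ which are not Zariski dense in $G$.*

**Corollary 1.3.** *The Jakobson–Naud bound, that only finitely many resonances satisfy $\Re s>\delta/2+\epsilon$ for each $\epsilon>0$, holds for:*

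1. *every $\Gamma$ with algebraic entries whose subgroups of critical exponent greater than $\delta/2$ are all Zariski dense;*
2. *all groups with algebraic entries in a nonempty open set of Schottky groups, for each $n$;*
3. *a dense set of Schottky groups of each rank $k\ge2$, for $n=3$.*

Theorem 1.1 follows from a fractal uncertainty principle. Put $d=n-1$. For $\chi\in C_c^\infty(\mathbb S^d\times\mathbb S^d)$ supported off the diagonal, let
$$\mathcal B_\chi f(x)=(2\pi h)^{-d/2}\int_{\mathbb S^d}|x-y|^{2i/h}\chi(x,y)f(y)\,dy.$$
Let $\Lambda(r)$ denote the $r$-neighborhood of $\Lambda$.

**Theorem 1.4.** *For all $\epsilon>0$, there exists $\rho\in(0,1)$ such that for all $\chi$ and $C_1>0$, we have*
$$\big\|1_{\Lambda(C_1h^\rho)}\mathcal B_\chi1_{\Lambda(C_1h^\rho)}\big\|_{L^2\to L^2}=O\big(h^{d/2-\sigma_\Gamma-\epsilon}\big).$$

*Remark.* When $\delta_*\le\delta/2$, this exponent is optimal, as one sees by testing on a ball of radius comparable to $h$. We do not know whether $\delta_*$ can be removed from Theorem 1.1, and we prove no lower bounds for resonances.

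### 1.1. Outline of the proof of Theorem 1.1

We reduce to bounding a matrix $(e^{ie^t\langle x,y\rangle})$ whose rows and columns are indexed by pieces of $\Lambda$ at resolution $e^{-t}$. As in the fast Fourier transform, it factors into layers of smaller matrices of the same kind, separated by diagonal unitaries. A suitable Schatten norm is submultiplicative along this factorization. We assume that the square root bound fails and show that the optimal exponent for this norm can be improved, which is absurd.

The first ingredient is cancellation between consecutive layers. If the square root bound fails, the large singular vectors are spread out. Then those of two consecutive layers cannot align, unless the relative holonomy of the two pieces of $\Lambda$ lies in an exponentially small set.

The second ingredient is that few orbits have exceptional holonomy. Those which are exceptional most of the time, at many scales, have growth rate at most about $\delta_*$. Their contribution is then bounded by Schur's test.

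*Remark.* The factorization goes back, in this subject, to Dyatlov–Jin [DJ17]. Arguing against an optimal exponent is inspired by Hochman [Hoc14] and Shmerkin [Shm19]. Lemma 5.1 is a form of escape from subvarieties [EMO05, BG08], and plays the role of the non-concentration property of [SW21]. Lemma 6.2 follows Bourgain–Dyatlov [BD17], with the sum-product theorem of He–de Saxcé [HdS22] as input.

### 1.2. Organization of the paper

Section 2 fixes notation. Section 3 states the main technical theorem and deduces Theorems 1.1 and 1.4 from it. Section 4 contains the Schatten norm estimates. Sections 5–7 treat holonomy, and Section 8 completes the proof. Section 9 concerns algebraic entries.

## 2. Preliminaries

We use the model $\mathbb H^n=\mathbb R^d\times\mathbb R_{>0}$, and call the two coordinates *position* and *height*. We take $o=(0,1)$ and assume it lies in the convex hull of $\Lambda$. Let $\hat G\supset G$ be the full Möbius group, $N$ the group of translations, and $a_s$ the dilation by $e^s$. Let $L=\mathbb R_{>0}\cdot\mathrm O(d)$. Its identity component $L^\circ$ is the holonomy group $AM$ of [SW21].

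Write $\iota(x)=x^*=x/|x|^2$ and $m_y(x)=(x^*-y)^*$. Every Möbius map with pole $y^*$ is $m_y$ followed by a similarity, and
$$m_y'(w)=I+2\langle w,y\rangle I+2(wy^T-yw^T)+O(|w|^2).\tag{2.1}$$

We use two standard facts. First, $\#\{\gamma\in\Gamma:|\gamma|\le t\}\le Ce^{\delta t}$ [Sul79]. Second, a subgroup of $G$ preserving no proper nonzero subspace of $\mathbb R^{n+1}$ is Zariski dense (see [CG74]).

### 2.1. States, paths, and trees

A *state* is a coset $u=Ng\in N\backslash\hat G$. We identify it with the $1$-jet $(p,\theta)$ of $g^{-1}\iota$ at $0$, which is a boundary point $p=g^{-1}\infty$ and a conformal frame $\theta$ at $p$. For $l\in L$ and $\gamma\in\Gamma$,
$$lu=(p,\theta l^T),\qquad u\gamma=\big(\gamma^{-1}p,(\gamma^{-1})'(p)\theta\big).$$
Fix $R$ large enough that the convex hull lies within $\log R$ of $\Gamma o$. Let $\mathcal C$ be the compact set of states $Ng$ such that $p\in\Lambda$ and $go$ has height in $[R^{-1},R]$.

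**Definition 2.1** (Path). A *path* of length $t$ from $u\in\mathcal C$ is a sequence $\gamma_0=e,\gamma_1,\dots,\gamma_t$ in $\Gamma$ such that $|\gamma_{s-1}^{-1}\gamma_s|\le R$ and $u_s:=a_su\gamma_s\in\mathcal C$ for all $s$. Its *displacement* is $\gamma_t$.

Along a path, the position of $g\gamma_so$ changes by $O(e^{-s})$ at step $s$. Hence $|\gamma_s|=s+O(1)$. Also $|(\gamma_s^{-1})'(p)|\asymp e^{-s}$ in the spherical metric. Thus $\gamma_s^{-1}$ contracts a ball of fixed radius about $p$ by a factor comparable to $e^{-s}$, with bounded distortion. In particular, $u\mapsto a_su\gamma_s$ is Lipschitz near $u$, uniformly in $s$.

Suppose $\infty\in g\Lambda$. A *vertex of level $s$* is an element $\gamma\in\Gamma$ with $a_sNg\gamma\in\mathcal C$. It has this state, and the position of $g\gamma o$. The hull of $g\Lambda$ contains the upward vertical ray from each of its points. We can therefore assign to each vertex a parent of the previous level within distance $R$. The descendants of a vertex of level $0$ form a *tree*, whose branches are paths. We translate its root to position $0$.

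### 2.2. Clouds and matrix norms

**Definition 2.2** (Cloud). A *$t$-cloud* is a finite family of points in $B(0,C)\subset\mathbb R^d$ which has at most $C$ points in each ball of radius $e^{-t}$, and lies within $Ce^{-t}$ of $g\Lambda$ for some $g\in\hat G$ with $\infty\in g\Lambda$.

The level $t$ positions of a tree form a $t$-cloud. Conversely, after moving its points by $O(e^{-t})$, a $t$-cloud is a union of boundedly many translates of subfamilies of such clouds. The part of a $t$-cloud in a ball of radius $e^{-s}$ has $O(e^{\delta(t-s)})$ points, and rescales to a $(t-s)$-cloud.

All our matrix norms do not increase under left or right multiplication by diagonal contractions. Expanding $\psi$ in a Fourier series gives the following lemma.

**Lemma 2.3.** *Let $\psi$ be smooth with bounded derivatives, and let $p_x,q_y$ be bounded vectors. Multiplying the $(x,y)$ entry of a matrix by $\psi(p_x,q_y)$ increases any such norm by at most a bounded factor.*

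## 3. Oscillatory matrices and their spectral bounds

For $t$-clouds $\mathcal X,\mathcal Y$, define
$$T_t(\mathcal X,\mathcal Y)=\big(e^{ie^t\langle x,y\rangle}\big)_{x\in\mathcal X,\,y\in\mathcal Y}.$$
By Lemma 2.3, its norms change only by bounded factors if the points move by $O(e^{-t})$. Hence the constant in Definition 2.2, and bounded changes of $t$, do not affect exponential growth rates.

**Theorem 3.1.** *For all $\epsilon>0$, we have $\|T_t(\mathcal X,\mathcal Y)\|\le C_\epsilon e^{(\sigma_\Gamma+\epsilon)t}$ for all $t$-clouds $\mathcal X,\mathcal Y$.*

*Proof that Theorem 3.1 implies Theorem 1.4.* We may assume that $\chi$ is supported near a pair of distinct limit points. Choose coordinates in which these are $0$ and $\infty$, and write the second variable as $y^*$. Up to bounded multiplication operators, the kernel is $h^{-d/2}e^{i\Phi/h}\chi$, where
$$\Phi(x,y)=\log(1-2\langle x,y\rangle+|x|^2|y|^2),\qquad\partial_y\Phi=-2m_y(x),\qquad\partial_x\Phi=-2m_x(y).$$
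Write the integrals as averages of sums over translates of $h\mathbb Z^d$, and remove $\chi$ by Lemma 2.3. The norm is then at most $Ch^{d/2}$ times the largest norm of a matrix $(e^{i\Phi(x,y)/h})$. Here $x$ and $y$ range over $h$-separated sets within $Ch^\rho$ of the respective copies of $\Lambda$.

Let $h=e^{-2t}$ and $\rho>\frac12$. Write $x=x_1+\xi$ and $y=y_1+\eta$, where $x_1,y_1$ lie in $e^{-t}$-nets of these copies of $\Lambda$ and $\xi,\eta=O(e^{-t})$. By Taylor's formula and Lemma 2.3, we may replace $\Phi(x,y)$ by
$$\Phi(x_1,y_1)-2\langle m_{y_1}(x_1),\eta\rangle-2\langle m_{x_1}(y_1),\xi\rangle.$$
The matrix is now a product $U_2\Delta U_1$, where $\Delta$ is a diagonal unitary indexed by $(x_1,y_1)$. The matrix $U_1$ is block diagonal in $y_1$, with blocks $(e^{-2ie^t\langle m_{y_1}(x_1),e^t\eta\rangle})_{x_1,\eta}$.

The map $m_{y_1}$ sends a limit point to $\infty$, so the points $m_{y_1}(x_1)$ form a $t$-cloud. The points $e^t\eta$ split into $O(h^{-d(1-\rho)})$ translates of $t$-clouds. Hence $\|U_1\|\le Ch^{-d(1-\rho)}e^{(\sigma_\Gamma+\epsilon)t}$, and the same holds for $U_2$. Take $\rho$ close to $1$. ∎

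*Proof that Theorem 1.4 implies Theorem 1.1.* If $\sigma_\Gamma\ge d/2$, the claim is the Lax–Phillips theorem [LP82]. Otherwise we apply [DZ16, Theorem 3]. It states that if the conclusion of Theorem 1.4 holds with some $\beta_0>0$ in place of $d/2-\sigma_\Gamma$, then for all $\epsilon>0$ there are only finitely many resonances with $\Re s>d/2-\beta_0+\epsilon$. ∎

## 4. Factorization and Schatten norms

Fix an integer $q\ge2$, and let $\|\cdot\|_{2q}$ be the Schatten norm. Define
$$[T]=\max_E\frac{\|1_ET\|_{2q}^{2q}}{|E|},$$
where $E$ ranges over nonempty sets of rows. Then $[\cdot]^{1/2q}$ is a norm to which Lemma 2.3 applies. Taking suprema over pairs of clouds, put
$$\beta=\limsup_{t\to\infty}\frac1t\log\sup\|T_t\|^2,\qquad\alpha=\limsup_{t\to\infty}\frac1t\log\sup[T_t].$$
We have $[T]\le\|T\|^{2q}$, and $\|T\|^{2q}$ is at most $[T]$ times the number of rows. Therefore
$$q\beta-\delta\le\alpha.\tag{4.1}$$
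We will use the Lieb–Thirring inequality [LT76]: for positive semidefinite $H,K$,
$$\operatorname{tr}(H^{1/2}KH^{1/2})^q\le\operatorname{tr}H^qK^q.\tag{4.2}$$
Below, $o(1)$ refers to $\ell\to\infty$ with $q$ fixed, uniformly over clouds.

### 4.1. Submultiplicativity

**Lemma 4.1.** *Let $T(g)$ be a finite family of matrices with row set $\mathcal X$. Suppose the average of $\|1_ET(g)\|_{2q}^{2q}$ over $g$ is at most $b|E|$ for all $E\subset\mathcal X$. Then there exist sets $\mathcal X=\mathcal X_1\supset\dots\supset\mathcal X_{k+1}=\varnothing$ with $k\le1+\log_2|\mathcal X|$ such that, for all $x\in\mathcal X_i\setminus\mathcal X_{i+1}$, the average of*
$$\big(1_{\mathcal X_i}T(g)T(g)^*1_{\mathcal X_i}\big)^q(x,x)$$
*is at most $2b$.*

*Proof.* The sum of these averages over $x\in\mathcal X_i$ is at most $b|\mathcal X_i|$. Let $\mathcal X_{i+1}$ be the set where the average exceeds $2b$. It has less than half the size of $\mathcal X_i$. ∎

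Let $t=m\ell$, and let $T=T_t(\mathcal X,\mathcal Y)$ come from two trees. For leaves $x,y$, let $x^k$ be the ancestor of $x$ of level $k\ell$, and $y^k$ the ancestor of $y$ of level $t-k\ell$. We call $(x^k,y^k)$ the *tile* of the entry $(x,y)$ at time $k\ell$.

For fixed $x^{k-1}$ and $y^k$, the corresponding *window* is the matrix
$$W=\big(e^{ie^t\langle x^k-x^{k-1},\,y^{k-1}-y^k\rangle}\big)_{x^k,\,y^{k-1}}.$$
It is of the form $T_\ell$, and its rows correspond to tiles at time $k\ell$.

**Lemma 4.2.** *For $1\le k\le m$, let $V_k$ be a set of tiles at time $k\ell$. Let $T^V$ be obtained from $T$ by erasing the entries whose tile is outside $V_k$ for some $k$. Then*
$$[T^V]\le\prod_{k=1}^mC\ell^{2q}b_k,\qquad b_k=\max_W[1_{V_k}W],$$
*where $W$ ranges over the windows ending at time $k\ell$.*

*Proof.* We have
$$\langle x,y\rangle=\sum_k\big\langle x^k-x^{k-1},\ y^k+(y^{k-1}-y^k)+(y-y^{k-1})\big\rangle.$$
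The terms involving $y-y^{k-1}$ are $O(e^{-t})$, and Lemma 2.3 removes them at a cost $C^m$. What remains is the matrix
$$\Delta_m1_{V_m}U_m\cdots\Delta_11_{V_1}U_1,$$
where $U_k$ is the direct sum of the windows ending at time $k\ell$ and $\Delta_k$ is a diagonal unitary.

Fix a set of rows $E$, and let $A$ be $1_E$ times the factors to the left of $1_{V_k}U_k$. Each row of $A$ is supported on tiles with a single value of $x^k$. Hence $A^*A$ is block diagonal in $x^k$.

Apply Lemma 4.1 to each matrix $1_{V_k}W$. This writes $1_{V_k}U_k$ as a sum of $O(\ell)$ terms $1_FU$. In each term, $K=UU^*$ is block diagonal in $y^k$, and the diagonal of $K^q$ is at most $2b_k$ on $F$. Put $H=1_FA^*A1_F$. Because of the two block structures, only diagonal entries contribute to $\operatorname{tr}H^qK^q$. By (4.2),
$$\|A1_FU\|_{2q}^{2q}\le\operatorname{tr}H^qK^q\le2b_k\operatorname{tr}H^q\le2b_k\|A\|_{2q}^{2q}.\tag{4.3}$$
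Sum the $O(\ell)$ terms and iterate, starting from $\|1_E\|_{2q}^{2q}=|E|$. ∎

### 4.2. Cancellation for typical holonomy

**Proposition 4.3.** *Suppose $\beta>\delta$. Let $\tau=\frac1{10}\min(\beta-\delta,1)$ and $q\ge(2\delta+2)/\tau$, and let $L_0\subset L$ be compact. For all large $\ell$ and all $2\ell$-clouds $\mathcal X,\mathcal Y$, put $T(g)=T_{2\ell}(\mathcal X,g\mathcal Y)$. Then there exist sets $\mathcal D_x\subset L_0$, for $x\in\mathcal X$, such that:*

1. *the $e^{-2\ell}$-neighborhood of $\mathcal D_x$ has Haar measure at most $e^{-\tau\ell/3}$;*
2. *$[1_{\{x:\,g\notin\mathcal D_x\}}T(g)]\le e^{(2\alpha-\tau/3)\ell}$ for all $g\in L_0$.*

*Proof.* Let $\mathbb E_g$ denote the average against a smooth bump function of radius $e^{-\ell}$ about $g_0\in L_0$. We first show that, for all $E\subset\mathcal X$,
$$\mathbb E_g\|1_ET(g)\|_{2q}^{2q}\le e^{(2\alpha-\tau)\ell}|E|.\tag{4.4}$$

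Write the points of the two clouds as $x+\xi$ and $y+\eta$, where $x,y$ lie in $e^{-\ell}$-nets and $\xi,\eta=O(e^{-\ell})$. By Lemma 2.3, we may replace the phase by
$$e^{2\ell}\big(\langle\xi,g_0y\rangle+\langle x,gy\rangle+\langle x,g_0\eta\rangle\big).$$
The matrix becomes $U_2\Delta(g)U_1$. Here $U_1$ and $U_2$ are direct sums of matrices $T_\ell$ and do not depend on $g$, while $\Delta(g)$ is diagonal with entries $e^{ie^{2\ell}\langle x,gy\rangle}$.

Split $U_1$ into $O(\ell)$ terms $1_FU$ as in Lemma 4.2, and fix one of them. Put
$$A=1_EU_21_F,\qquad H=A^*A,\qquad K=UU^*.$$
Then $H$ is block diagonal in $x$ and $K$ is block diagonal in $y$. As in (4.3),
$$\operatorname{tr}H^qK^q\le e^{(2\alpha+o(1))\ell}|E|.\tag{4.5}$$

The matrix $A$ has rank at most $|E|$. Hence the parts of $H$ or $K$ with spectrum below $e^{(\beta-\tau)\ell}$ contribute to (4.4) at most
$$e^{q(2\beta-\tau+o(1))\ell}|E|\le e^{(2\alpha-2+o(1))\ell}|E|,$$
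by (4.1). Divide the rest of each spectrum into $O(\ell)$ dyadic intervals. Let $Q=\bigoplus_xQ_x$ and $P=\bigoplus_yP_y$ be the spectral projections of $H$ and $K$ onto $[a,2a)$ and $[b,2b)$, where $a,b\ge e^{(\beta-\tau)\ell}$. Then
$$\|AQ\Delta PU\|_{2q}^{2q}\le(4ab)^q\|Q\Delta P\|_4^4.$$
Put $\Sigma=\sum_{x,y}Q_x(y,y)P_y(x,x)$. Since $(ab)^q\Sigma\le\operatorname{tr}H^qK^q$, by (4.5) it suffices to prove
$$\mathbb E_g\|Q\Delta(g)P\|_4^4\le Ce^{-2\tau\ell}\,\Sigma.\tag{4.6}$$

Expanding the trace gives
$$\|Q\Delta(g)P\|_4^4=\sum_{x,x',y,y'}Q_x(y,y')P_y(x',x)\cdot Q_{x'}(y',y)P_{y'}(x,x')\cdot e^{-ie^{2\ell}\langle x-x',\,g(y-y')\rangle}.$$
By Cauchy–Schwarz, the sum of the absolute values is at most
$$\sum|Q_x(y,y')|^2|P_y(x',x)|^2=\Sigma.$$

Consider the terms with $|x-x'|,|y-y'|\ge e^{-\ell/3}$. The orbits of $L$ in $\mathbb R^d\setminus\{0\}$ are open, so the gradient of the phase in $g$ is comparable to $e^{2\ell}|x-x'||y-y'|\ge e^{4\ell/3}$. One integration by parts bounds the average of the exponential by $Ce^{-\ell/3}$. These terms therefore satisfy (4.6).

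Now let $I=B(x,e^{-\ell/3})$, and let $W$ be a block of $U_1$. In $1_IW$, Lemma 2.3 allows us to move the column points by $e^{-2\ell/3}$. The result is a matrix $T_{2\ell/3}$ with each column repeated $O(e^{\delta\ell/3})$ times. Since $bP\le K$, we get
$$\|1_IP_y\|^2\le b^{-1}e^{(\delta/3+2\beta/3+o(1))\ell}\le e^{-2\tau\ell}.$$
Consequently,
$$\sum_{x'\in I}|P_y(x',x)|^2=\|1_IP_ye_x\|^2\le e^{-2\tau\ell}P_y(x,x).$$
The same argument applies to $Q_x$. Using Cauchy–Schwarz as before, the terms with $|x-x'|<e^{-\ell/3}$ or $|y-y'|<e^{-\ell/3}$ also satisfy (4.6). This proves (4.4).

By Lemma 2.3, moving $g$ by $O(e^{-2\ell})$ changes the norms of $T(g)$ by bounded factors. So (4.4) holds, up to a constant, for the average over an $e^{-2\ell}$-net of a compact neighborhood of $L_0$. Apply Lemma 4.1 to this family. For $x\in\mathcal X_i\setminus\mathcal X_{i+1}$, let $\mathcal D_x$ be the union of the cells of those net points at which the diagonal entry in that lemma exceeds $e^{(2\alpha-\tau/2)\ell}$. Markov's inequality gives (1). Applying (4.2) to each of the $O(\ell)$ sets $\mathcal X_i\setminus\mathcal X_{i+1}$ gives (2). ∎

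## 5. Non-concentration on subvarieties

This is the only section in which the definition of $\delta_*$ enters the proof of Theorem 3.1. Fix $\kappa>\delta_*$ for Sections 5 and 6.

**Lemma 5.1.** *Let $\mathcal V$ be the space of polynomial functions on $G$ of degree at most $D$, with a fixed inner product, and let $m_0=\dim\mathcal V$. There exist $A,c>0$ such that the following holds for all large $r$. Let $\omega_1,\dots,\omega_{m_0}$ be independent random elements of $\Gamma$ with $|\omega_i|\le r$ and atoms of mass at most $e^{-\kappa r}$. Then for all unit $F\in\mathcal V$,*
$$\mathbb P\big(|F(\omega_1\cdots\omega_{m_0})|\le e^{-Ar}\big)\le e^{-cr}.$$

*Proof.* For a subspace $\mathcal W\subset\mathcal V$, write $\mathcal W^g=\{F(g\,\cdot):F\in\mathcal W\}$. Translation by $g$ distorts norms by at most $e^{C(|g|+1)}$. Call $\mathcal W$ *$\rho$-null at $g$* if $|F(g)|\le\rho\|F\|$ for all $F\in\mathcal W$.

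By compactness, every nonzero $G$-invariant subspace contains a unit $F$ with $|F(e)|\ge1/C$. Hence there exists $A_0$ such that no subspace within $e^{-A_0r}$ of a nonzero invariant one is $e^{-A_0r}$-null at any $g$ with $|g|\le m_0r$. Call the other nonzero subspaces *generic*.

*Claim.* There exist $A'$ and $\kappa_0<\kappa$ such that, for all generic $\mathcal W$ and all $|\omega'|\le r$, at most $e^{\kappa_0r}$ elements $\omega\in\Gamma$ with $|\omega|\le r$ satisfy $\operatorname{dist}(\mathcal W^\omega,\mathcal W^{\omega'})\le e^{-A'r}$.

Say that $g$ *moves* a subspace by the largest distance to that subspace from the image of one of its unit vectors. For $S\ge2$, consider the following data:

- $(n+1)^2$ elements of $G$ of norm at most $S$, such that every proper nonzero subspace of $\mathbb R^{n+1}$ is moved by at least $1/S$ by one of them;
- a subspace of $\mathcal V$ at distance at least $1/S$ from all invariant subspaces.

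These data form a compact semialgebraic family. The elements generate a Zariski dense subgroup, so one of them moves the subspace of $\mathcal V$. The minimum over the family of the largest such movement is a positive semialgebraic function of $S$. It is therefore at least $S^{-A_1}$ for large $S$.

Take $S=e^{A_2r}$ with $A_2\ge A_0$ large, and take $A'$ much larger than $A_1A_2$. For $\omega$ as in the claim, $\omega\omega'^{-1}$ moves $\mathcal W$ by less than $S^{-A_1}$. Among these matrices, choose a basis of their linear span with maximal volume. The others are combinations of the basis with coefficients of modulus at most $1$. By the previous paragraph, some proper nonzero $W\subset\mathbb R^{n+1}$ is moved by at most $1/S$ by the basis, hence by $O(1/S)$ by all of them. So each $\omega$ maps the unit vectors of $\omega'^{-1}W$ to within $O(e^{r}/S)$ of $W$. For $A_2$ large, the claim follows from the definition of $\delta_*$.

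We now show by downward induction on $j$ that there exist $B_j,c_j>0$ such that each $j$-dimensional $\mathcal W$ is $e^{-B_jr}$-null at $\omega_j\cdots\omega_{m_0}$ with probability $\pi\le e^{-c_jr}$. If $\mathcal W$ is not generic, and in particular if $j=m_0$, then $\pi=0$.

Otherwise, let $\omega,\omega'$ be independent copies of $\omega_j$, and put $g=\omega_{j+1}\cdots\omega_{m_0}$. By Cauchy–Schwarz, both $\mathcal W^\omega$ and $\mathcal W^{\omega'}$ are $e^{(C-B_j)r}$-null at $g$ with probability at least $\pi^2$. They lie within $e^{-A'r}$ of each other with probability at most $e^{(\kappa_0-\kappa)r}$. If they do not, their sum contains a $(j+1)$-dimensional subspace, determined by $\omega,\omega'$, which is then $e^{(2C+A'-B_j)r}$-null at $g$. For $B_j$ large, this gives
$$\pi^2\le e^{(\kappa_0-\kappa)r}+e^{-c_{j+1}r}.$$
The case $j=1$ is the lemma. ∎

Put $B=B(0,\frac1{10})$.

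**Definition 5.2** (Chain). An *$r$-chain of length $m$* is a sequence of independent random elements $f_1,\dots,f_m\in G$ such that:

- $f_i\in k_i^{-1}\Gamma k_{i-1}$, where the $k_i$ are deterministic and lie in a fixed compact subset of $\hat G$;
- $f_i(B(0,10))\subset B$ and $|f_i'(0)|\asymp e^{-r}$;
- the law of $f_i$ has atoms of mass at most $e^{-\kappa r}$.

We write $\Pi=f_m\cdots f_1$.

The maps $\iota f_i^{-1}\iota$, taken in the opposite order, form the *reversed chain*. A product $f$ of $j$ consecutive maps has bounded distortion on $B(0,1)$ and satisfies $|f|=jr+O(1)$. Its partial products thus stay near a geodesic at prescribed distances, so $f$ determines its factors up to boundedly many choices. Hence the law of $f$ has atoms $O(e^{-\kappa jr})$.

From now on, $r$ is large in terms of $m$. Implied constants may depend on $m$, but the constants $c_i$ and $j_i$ below do not.

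**Lemma 5.3.** *There exist $c_1,j_1>0$ such that for all $r$-chains, $p\in B$, and $e^{-mr}\le\rho\le e^{-j_1r}$, each of the following events has probability at most $\rho^{c_1}$.*

1. *$\Pi(p)$ is within $\rho$ of a given point, sphere, or hyperplane.*
2. *$|\mathcal Q(\theta)|\le\rho$, where $\theta=e^{mr}|\Psi'(0)|^{-1}(\Psi\Pi)'(p)$. Here $\Psi\in G$ is given, with pole outside $B(0,2)$, and $\mathcal Q$ is a given polynomial function on $L^\circ$ of degree at most $d^2$ and norm $1$.*

*Proof.* Let $i$ be a multiple of $m_0$ with $ir$ comparable to a small fixed multiple of $\log(1/\rho)$. For (1), let $g$ be the product of the last $i$ maps. For (2), let $g$ be the product of the first $i$ maps. Condition on the remaining maps.

In (1), the event implies $|\mathcal Q_0(g(w))|\le C\rho$, for a fixed $w\in B$ and a fixed quadratic polynomial $\mathcal Q_0$ of norm $1$. In (2), we have $\theta=le^{ir}(m_yg)'(p)$, with $y$ and $l$ fixed in compact sets.

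In the light cone model, $\lambda=|g'(w)|^{-1}$ is linear in the entries of $g$, while $\lambda g(w)$ and $\lambda^2g'(w)$ are polynomial. On the support of the chain, $\lambda\asymp e^{ir}$. Clearing denominators, each event implies $|F(g)|\le e^{Cir}\rho$ for a polynomial $F$ of bounded degree. Evaluating $F$ at a suitable translation in (1), or at $m_y^{-1}$ times a suitable linear map in (2), shows that $\|F\|\ge e^{-Cir}$. Divide the $i$ maps into $m_0$ equal groups, and apply Lemma 5.1 with a slightly smaller $\kappa$. ∎

## 6. Equidistribution of holonomy

Let $\mathsf E$ be the real algebra spanned by $L^\circ$. It is $\mathbb R$, $\mathbb C$, or $\mathrm{Mat}_d(\mathbb R)$, and so it is simple. We use the following case of [HdS22, Theorem 2.1].

**Theorem 6.1** (He–de Saxcé). *For all $c>0$, there exist $k\in\mathbb N$ and $\epsilon,c'>0$ such that the following holds for all large $\eta$. Let $\mu$ be a probability measure on $B(0,\eta^\epsilon)\subset\mathsf E$. Suppose that for all $\rho\in[\eta^{-1},\eta^{-\epsilon}]$, it gives mass at most $\rho^c$ to the $\rho$-neighborhood of each affine hyperplane and to each set $\{\theta:|\det_{\mathsf E}(\theta-\theta_0)|\le\rho\}$. If $\theta_1,\dots,\theta_k$ are independent with law $\mu$, then*
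$$|\mathbb Ee^{i\xi(\theta_1\cdots\theta_k)}|\le\eta^{-c'}\qquad\text{for all }\xi\in\mathsf E^*\text{ with }|\xi|=\eta.$$

The $\theta_i$ may also have different laws satisfying the hypotheses. Indeed, $k$ applications of Cauchy–Schwarz replace each $\theta_i$ by the difference of two independent copies. Every product of such differences gives a nonnegative expectation. So the resulting expectation is at most $k^k$ times the one for the average of the $k$ difference laws, and this average satisfies the hypotheses.

**Lemma 6.2.** *There exist $c_2,j_2>0$ such that for all $r$-chains, $p,z\in B$, and $e^{j_2r}\le|\zeta|\le e^{mr}$, we have*
$$|\mathbb Ee^{i\langle\zeta,m_z(\Pi(p))\rangle}|\le|\zeta|^{-c_2}.$$

*Proof.* Take $k,\epsilon$ from Theorem 6.1 with $c=c_1/2$. For $j_2$ large, we can choose a multiple $s$ of $r$ such that
$$(2k+\tfrac54)s\le\log|\zeta|\le(2k+\tfrac74)s.$$
Write $m_z\Pi=A_0B_1A_1\cdots B_kA_k\Pi_0$, where each $A_i$ and $B_i$ is a product of $s/r$ maps, and $A_0$ also absorbs $m_z$. Condition on the $A_i$. Let $w,\tilde w$ be independent copies of $A_k\Pi_0(p)$, and put $F=A_0B_1\cdots A_{k-1}B_k$. By Cauchy–Schwarz, the square of our expectation is at most
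$$\mathbb E_{w,\tilde w}\big|\mathbb E_{B_1,\dots,B_k}e^{i\langle\zeta,F(w)-F(\tilde w)\rangle}\big|.$$
We have $|w-\tilde w|\le Ce^{-s}$. Bounded distortion gives
$$F(w)-F(\tilde w)=\theta_1\cdots\theta_k(w-\tilde w)+O(e^{-(2k+2)s}),\qquad\theta_i=(A_{i-1}B_i)'(A_i(0)).$$
The error changes the phase by $O(e^{-s/4})$, and the $\theta_i$ are independent.

By Lemma 5.3(1), we have $|w-\tilde w|\ge e^{-9s/8}$ outside an event of probability $O(e^{-c_1s/8})$. The phase is then a linear functional of $\prod_i(e^{2s}\theta_i)$ whose norm $\eta$ lies in $[C^{-1}e^{s/8},Ce^{3s/4}]$.

The polynomials in the hypotheses of Theorem 6.1 have norms bounded below on the cone $L^\circ$, because their top homogeneous parts do. For $j_2$ large we have $\eta^{-\epsilon}\le e^{-2j_1r}$, so Lemma 5.3(2) verifies these hypotheses. Theorem 6.1 finishes the proof. ∎

Fix an invariant inner product on the Lie algebra $\mathfrak l$ of $L^\circ$, with orthonormal basis $(Z_i)$. For an irreducible unitary representation $\chi$ of $L^\circ$, define $|\chi|\ge0$ by $-\sum_id\chi(Z_i)^2=|\chi|^2$. Then $\|d\chi(Z)\|\le|\chi||Z|$.

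**Lemma 6.3.** *There exist $c_3,j_3>0$ such that for all $r$-chains, $p\in B$, $\Psi\in G$ with $\Psi(B(0,10))\subset B$, and $e^{j_3r}\le|\chi|\le e^{mr/3}$, we have*
$$\big\|\mathbb E\chi\big((\Psi\Pi)'(p)\big)\big\|\le|\chi|^{-c_3}.$$

*Proof.* Put $h=1/|\chi|$. Write $\Pi=\Pi_3\Pi_2\Pi_1$, where $\Pi_1$ and $\Pi_3$ each contain at least $m/3$ maps, and $\Pi_2$ contracts by a factor between $h^{0.76}$ and $h^{0.75}$. Condition on $\Pi_2$. Put $f=\Psi\Pi_3$ and $x=\Pi_2\Pi_1(p)$, and let $\tilde x$ be an independent copy of $x$. By Cauchy–Schwarz in $f$, it suffices to show, for fixed $x$ and a fixed unit vector $v$, that
$$\mathbb E_{\tilde x}\|M_{\tilde x}v\|^2\le h^c,\qquad M_{\tilde x}=\mathbb E_f\,\chi\big(f'(\tilde x)^{-1}f'(x)\big).$$

Let $w=x-\tilde x=O(h^{3/4})$ and $y=(f^{-1}(\infty)-\tilde x)^*$. By (2.1),
$$f'(\tilde x)^{-1}f'(x)=m_y'(w)=\exp\big(Z(w,y)+O(h^{3/2})\big),$$
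where $Z(w,y)=2\langle w,y\rangle I+2(wy^T-yw^T)$. The point $y$ is $m_{\tilde x}$ applied to the image of a fixed point of $B$ under the reversed chain of $\Pi_3$. So Lemma 6.2 applies to $y$.

We now pass to Euclidean Fourier analysis. Let $\psi$ be an $L^2$-normalized bump function of radius $h^{2/3}$ on $\mathfrak l$, and put $F_v(Z)=\psi(Z)\chi(e^Z)v$. The map $v\mapsto F_v$ is an isometry. For $|Z_0|\le Ch^{3/4}$, the Baker–Campbell–Hausdorff formula and differentiation give, in $L^2$,
$$F_{\chi(e^{Z_0})v}=F_v(\cdot+Z_0)+O(h^{1/12}),\qquad h^2\Delta F_v+F_v=O(h^{1/3}).$$
By the second formula, the probability measure $\nu=\|\widehat{F_v}(\xi)\|^2d\xi$ on $\mathfrak l^*$ has all but $O(h^{2/3})$ of its mass in $\frac12\le h|\xi|\le2$. By the first formula,
$$\|M_{\tilde x}v\|^2=\int\big|\mathbb E_fe^{i\xi(Z(w,y))}\big|^2\,d\nu(\xi)+O(h^{1/12}).$$
The measure $\nu$ does not depend on $\tilde x$.

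Write $\xi(Z(w,y))=\langle b_\xi w,y\rangle$. The elements $Z(w,y)$ span $\mathfrak l$, so $\|b_\xi\|\asymp|\xi|$. Fix $\xi$ with $|\xi|\asymp1/h$. Then $|b_\xi w|\le Ch^{-1/4}$. Moreover, $|b_\xi w|\ge h^{-1/8}$ unless $\tilde x$ lies within $Ch^{7/8}$ of a fixed hyperplane. Pulling back by $\Pi_2$ and using Lemma 5.3(1), that event has probability at most $h^{c_1/10}$. Outside it, Lemma 6.2 bounds the inner expectation by $h^{c_2/8}$. ∎

**Proposition 6.4.** *For all $c\in(0,1)$, there exist $k\in\mathbb N$ and a multiple $m$ of $2k$ such that the following holds for all large $r$, with $\ell=kr$. Suppose that the $e^{-4\ell}$-neighborhood of $\mathcal B\subset B\times L^\circ$ meets each fiber $\{z\}\times L^\circ$ in a set of Haar measure $O(e^{-c\ell})$. Then for all $r$-chains of length $m$ and all $p\in B$,*
$$\mathbb P\big((\Pi(p),e^{mr}\Pi'(p))\in\mathcal B\big)\le e^{-c\ell/4}.$$

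*Proof.* Let $D=\dim L$. Fix $k\ge2Dj_3/c$ and $J\ge(5D+1)k/(c_3j_3)$, and put $m=20kJ$. Write
$$\Pi=S_J\Pi_J\cdots S_1\Pi_1,$$
where each $\Pi_i$ contains $15k$ maps and each $S_i$ contains $5k$ maps. Condition on the $S_i$, and put $p_0=p$ and $p_i=S_i(0)$. Up to an error $O(e^{-5\ell})$, our random pair equals $(p_J,\Theta)$, where
$$\Theta=e^{mr}(S_J\Pi_J)'(p_{J-1})\cdots(S_1\Pi_1)'(p_0).$$
The $J$ factors are independent. By Lemma 6.3,
$$\|\mathbb E\chi(\Theta)\|\le e^{-(5D+1)\ell}\qquad\text{whenever }e^{j_3r}\le|\chi|\le e^{5\ell}.$$

The probability in question is at most $\mathbb E\varphi(\Theta)$, for a function $\varphi\ge0$ which is smooth at scale $e^{-9\ell/2}$ and has $\int\varphi=O(e^{-c\ell})$. Apply Fourier inversion on $L^\circ$, using $\int_{|\chi|\le S}(\dim\chi)^2d\chi=O(S^D)$. The range $|\chi|\le e^{j_3r}$ contributes $O(e^{Dj_3r-c\ell})=O(e^{-c\ell/2})$. The middle range contributes $O(e^{-\ell})$. The range $|\chi|>e^{5\ell}$ is negligible by smoothness. ∎

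## 7. Counting paths with exceptional holonomy

Fix $c\in(0,1)$. Call $\mathcal B\subset\mathcal C$ *$\ell$-thin* if its $e^{-3\ell}$-neighborhood meets each $L$-orbit in a set of Haar measure at most $e^{-c\ell}$.

**Definition 7.1** (Test). A *test at scale $\ell$* is a family of $\ell$-thin sets $\mathcal B_{s,\omega}$, indexed by $\omega\in\Gamma$ and by the *checkpoints* $s\in2\ell\mathbb Z_{\ge0}$. A path is *exceptional* at $s$ if $u_s\in\mathcal B_{s,\omega}$ for $\omega=\gamma_s^{-1}\gamma_{s+2\ell}$.

**Proposition 7.2.** *For all $\kappa>\delta_*$, there exist $J\in\mathbb N$ and $\epsilon>0$ with the following property. There are arbitrarily large scales $\ell_1,\dots,\ell_J$, with $2\ell_{j-1}\mid\ell_j$, such that the following holds for all large multiples $t$ of $2\ell_J$ and all tests at these scales. Consider the paths of length $t$ which, for each $j$, are exceptional at all but at most $\epsilon t/(2\ell_j)$ checkpoints of scale $\ell_j$. These paths have at most $e^{\kappa t}$ distinct displacements.*

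*Proof.* Fix $\delta_*<\kappa_1<\kappa_2<\kappa$. Take $k,m$ from Proposition 6.4, for chains defined using $\kappa_1$.

Given tests at scales $\ell_1,\dots,\ell_j$, define the *weight* of a path as the product of a factor $e^{-\ell_i}$ for each nonexceptional checkpoint of each scale $\ell_i$. The weight of $\omega\in\Gamma$ is the supremum of the weights of the paths of length $t$ with displacement $\omega$, from any initial state. Let $Z_j(t)$ be the supremum, over all tests, of the total weight of $\Gamma$. Put $p_j=\limsup\frac1t\log Z_j(t)$, so that $p_0\le\delta$.

We show that, given the earlier scales, there are arbitrarily large choices of $\ell_j$ for which
$$p_j\le\bar p-c',\qquad\bar p=\max(p_{j-1},\kappa_2),\tag{7.1}$$
where $c'>0$ is independent of $j$ and of the scales.

Let $r$ be a large multiple of $2\ell_{j-1}$, or any large integer if $j=1$. Put $\ell_j=\ell=kr$, and cut paths into stretches of length $t_0=(m+2k)r$. Fix the initial state up to an error $e^{-6\ell}$, at a cost independent of $t$. By the uniform Lipschitz bound of Section 2.1, the displacements of the earlier stretches determine the initial state of each stretch up to $O(e^{-6\ell})$. It therefore suffices to bound by $e^{(\bar p-c')t_0}$ the total weight of one stretch whose initial state is within $O(e^{-6\ell})$ of a given $u$.

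Cut the stretch into $m+2k$ blocks of length $r$, with displacements $\omega_i$. Let $w_i(\omega)\le1$ be the weight of $\omega$ in block $i$, for the first $j-1$ scales. Then $\sum_\omega w_i(\omega)\le e^{(\bar p+o(1))r}$ as $r\to\infty$. The weight of the stretch is at most
$$\Big(\prod_iw_i(\omega_i)\Big)\big(e^{-\ell}+1_{\text{exceptional at }mr\text{ for scale }\ell}\big).$$

Choose finitely many charts in $G$ which map $B(0,10)$ to small balls, and whose images of $B(0,\frac1{20})$ cover the sphere. At a bounded cost, fix charts $k_i$ whose images of $B(0,\frac1{20})$ contain the base points of the states at the times $ir$. Restrict $w_i$ to the elements which occur with these charts. By Section 2.1, the maps $f_i=k_i^{-1}\omega_i^{-1}k_{i-1}$ then satisfy the first two conditions of Definition 5.2.

If some restricted $w_i$ has total mass at most $e^{\kappa_1r}$, we gain a factor $e^{-(\kappa_2-\kappa_1)r}$. Otherwise, normalizing the $w_i$ gives an $r$-chain. Condition on the last $2k$ blocks, which determine the thin set at the checkpoint $mr$. In charts, the state at that time is within $e^{-5\ell}$ of
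$$\big(\Pi(p),e^{mr}\Pi'(p)\theta\big),\qquad\text{where }u=(p,\theta).$$
By Proposition 6.4, the exceptional event has probability at most $e^{-c\ell/4}$. The total weight is thus at most
$$e^{(\bar p+o(1))t_0}\big(e^{-(\kappa_2-\kappa_1)r}+e^{-\ell}+e^{-c\ell/4}\big).$$
This proves (7.1), since $t_0/r$ is fixed.

Choose $J>\delta/c'$, so that $p_J\le\kappa_2$, and choose $\epsilon<(\kappa-\kappa_2)/J$. Each path in the statement has weight at least $e^{-J\epsilon t}$. The proposition follows. ∎

## 8. Proof of Theorem 3.1

We must show that $\beta\le\max(\delta,2\delta_*)$. Suppose otherwise. Fix $\kappa\in(\delta_*,\beta/2)$, and take $\tau$ as in Proposition 4.3. Fix $q$ large enough for that proposition and such that $2q\kappa<q\beta-\delta$. By (4.1),
$$2q\kappa<\alpha.\tag{8.1}$$
Take $J,\epsilon$ and large scales $\ell_1,\dots,\ell_J$ from Proposition 7.2, with $c=\tau/4$. We will bound $[T]$ for $T=T_t(\mathcal X,\mathcal Y)$. By Section 2.2, we may assume that the clouds come from trees and that $2\ell_J\mid t$.

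### 8.1. Exceptional tiles

Let $\ell$ be one of the scales. Partition $\Lambda$ into cells of diameter at most $e^{-2\ell}$, such that each ball of that radius meets boundedly many cells. For each cell $\mathsf c$, fix $g_{\mathsf c}\in G$ with $g_{\mathsf c}o=o$ and $g_{\mathsf c}^{-1}\infty\in\mathsf c$.

Every $u\in\mathcal C$ based in $\mathsf c$ can be written as $u=Nl(u)\varrho g_{\mathsf c}$. Here $\varrho$ is a rotation about $o$ of size $O(e^{-2\ell})$ which depends only on the base point, and $l(u)$ lies in a fixed compact subset of $L$. Let $\mathcal X_{\mathsf c}$ be the family of positions of the points $g_{\mathsf c}\omega o$, where $\omega$ ranges over the displacements of paths of length $2\ell$ starting over $\mathsf c$. This is a $2\ell$-cloud.

Consider a window of length $2\ell$ whose two parent vertices have states $u,v$ over the cells $\mathsf c,\mathsf c'$. After moving its rescaled points by $O(e^{-2\ell})$, it is a submatrix of
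$$T_{2\ell}(\mathcal X_{\mathsf c},g\mathcal X_{\mathsf c'}),\qquad g=l(u)^Tl(v).$$
Proposition 4.3 gives sets $\mathcal D_\omega(\mathsf c,\mathsf c')$. Call the row $\omega$ of the window, and the corresponding tile, *exceptional at scale $\ell$* if $g\in\mathcal D_\omega(\mathsf c,\mathsf c')$. For every window $W$, we then have
$$[W]\le e^{(2\alpha+o(1))\ell},\qquad[1_{\mathrm{nonexceptional}}W]\le e^{(2\alpha-c)\ell}.\tag{8.2}$$

By Proposition 4.3(1), for fixed $v$ and $\omega$ the exceptional states $u$ form an $\ell$-thin set. For fixed $u$ and $\omega$, so do the exceptional states $v$. Hence, for a fixed leaf $y$, having an exceptional tile is a test on the path to $x$. Likewise, for a fixed leaf $x$, it is a test on the path to $y$.

### 8.2. Decomposition of the matrix

Call an entry of $T$ *$j$-regular* if more than $\epsilon t/(2\ell_j)$ of its tiles at positive multiples of $2\ell_j$ are nonexceptional at scale $\ell_j$. Write
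$$T=T^{(0)}+\sum_{j=1}^JT^{(j)},$$
where $T^{(0)}$ contains the entries which are regular for no $j$, and $T^{(j)}$ contains those for which $j$ is the largest regular index.

By Proposition 7.2, each row and each column of $T^{(0)}$ has at most $e^{\kappa t}$ nonzero entries. Schur's test gives
$$[T^{(0)}]\le\|T^{(0)}\|^{2q}\le e^{2q\kappa t}.$$

For $j\ge1$, split $T^{(j)}$ according to which tiles are exceptional at each of the scales $\ell_j,\dots,\ell_J$. There are at most $2^{t/\ell_j}$ patterns. Each pattern is a set of conditions on the tiles at multiples of $2\ell_j$. So Lemma 4.2 applies with windows of length $2\ell_j$. By (8.2), each piece satisfies
$$[\,\cdot\,]\le\exp\big((\alpha+o(1)-\epsilon c/2)t\big),$$
where $o(1)\to0$ as $\ell_1\to\infty$. Summing the pieces costs a factor $2^{2qt/\ell_j}$.

Since $\epsilon$ and $c$ do not depend on the scales, taking $\ell_1$ large gives
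$$\alpha\le\max(2q\kappa,\ \alpha-\epsilon c/4).$$
This contradicts (8.1) and proves Theorem 3.1. ∎

## 9. Groups with algebraic entries

*Proof of Theorem 1.2.* Let $\delta_0$ be the supremum in the statement. A subgroup which is not Zariski dense preserves a proper nonzero subspace, so $\delta_0\le\delta_*$.

Conversely, let $S$ be one of the sets counted in the definition of $\delta_*$, with $A$ and $r$ large. Let $\Gamma_S$ be the group generated by $S^{-1}S$, and suppose it is Zariski dense. Then it spans $\mathrm{Mat}_{n+1}(\mathbb R)$, and we can find a basis consisting of products of at most $(n+1)^2$ elements of $S^{-1}S$.

The determinant of this basis is a nonzero element of a fixed number field, of logarithmic height $O(r)$. So it has modulus at least $e^{-Cr}$. On the other hand, fix unit vectors $w\in W$ and $w'\perp W$. Every basis element $g$ satisfies $|\langle gw,w'\rangle|\le e^{(C-A)r}$, so the determinant has modulus at most $e^{(C'-A)r}$. This is impossible for $A$ large. Hence $\Gamma_S$ has critical exponent at most $\delta_0$.

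The group $\Gamma$ is word hyperbolic, so it has the rapid decay property [Jol90, dlH88]: convolution by a function $f$ supported in $\{|\gamma|\le r\}$ has norm at most $P(r)\|f\|_2$ on $\ell^2(\Gamma)$, for a fixed polynomial $P$. Applying this and Cauchy–Schwarz to $(1_{S^{-1}}*1_S)^{*k}$ gives
$$|S|^{2k}\le\#\{\gamma\in\Gamma_S:|\gamma|\le2kr\}^{1/2}\,P(r)^{2k}|S|^k.$$
Taking $k$th roots and letting $k\to\infty$ yields $|S|\le P(r)^2e^{\delta_0r}$. Thus $\delta_*\le\delta_0$. ∎

*Proof of Corollary 1.3.* Part (1) follows from Theorems 1.1 and 1.2.

For (2), fix $k$ with $2k-1>(d+1)^2$. Choose $2k$ points of $\mathbb S^d$, no $d+2$ of which lie on a $(d-1)$-sphere. Take $k$ generators with these fixed points and with translation length $\lambda$, where $\lambda$ is large. Every $(d-1)$-sphere $S$ meets at most $d+1$ of the Schottky balls. Since Möbius maps preserve spheres, $S$ meets at most $(d+1)^j$ balls of generation $j$. Therefore
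$$\dim(\Lambda\cap S)\le\frac{\log(d+1)}{\lambda-O(1)},\qquad\delta\ge\frac{\log(2k-1)}{\lambda+O(1)},$$
and these bounds persist under small perturbations of the generators. A nonelementary subgroup which is not Zariski dense has its limit set in some such $S$. Its critical exponent is the dimension of its conical limit set [BJ97], so it is less than $\delta/2$. Now apply (1).

For (3), apply weak approximation to $\mathrm{SL}_2$ over $\mathbb Q(i)$, at the complex place and at the two places above $5$. We can approximate any Schottky generators by elements which generate a $5$-adic Schottky group at one of these two places and are integral at the other. The trace of each nontrivial word then has absolute value greater than $1$ at the first place and at most $1$ at the second. So it is not rational, and hence not real.

A nonelementary subgroup which is not Zariski dense in $G$ preserves a circle, and so contains a nontrivial element with real trace. There are therefore no such subgroups, and $\delta_*=0$ by Theorem 1.2. ∎
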